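\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\dP}{d_{\mathrm{P}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Diff}{Diff}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{definition}[theo]{{\sc Definition}}

\title[The pressure distance]{The pressure distance on the space of negatively curved metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the pressure metric, defined by the measure of maximal entropy, on the space of all negatively curved metrics on a closed manifold. It is only a weak Riemannian metric, so its path distance could vanish. We show in every dimension that this distance controls the marked length spectrum, with a logarithmic modulus of continuity. No curvature pinching is assumed along paths. For surfaces it follows that the pressure distance is a genuine distance on the space of negatively curved metrics up to isotopy and scaling. The main step is a polynomial mixing estimate for the Bowen--Margulis measure whose constants depend only on coarse geometry.
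\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension at least two, and let $\calN$ be the space of smooth metrics of negative sectional curvature on $M$. For $g\in\calN$, denote by $\Phi_t$ the geodesic flow, by $h(g)$ its topological entropy, and by $m_g$ its probability measure of maximal entropy, the Bowen--Margulis measure. The {\it pressure metric} assigns to a symmetric $2$-tensor $\dot g\in T_g\calN$ the number
\begin{equation}\label{PressureDef}
\|\dot g\|_g^2:=h(g)\lim_{T\to\infty}\frac1T\,
\Var_{m_g}\Big(\int_0^T\tfrac12\,\dot g(\Phi_tv,\Phi_tv)\,dt\Big).
\end{equation}
This is the pull-back of the pressure form of McMullen \cite{Mc} and Bridgeman--Canary--Labourie--Sambarino \cite{BCLS} under the map that sends a metric to its geodesic flow. On the hyperbolic metrics of a surface it is a multiple of the Weil--Petersson metric \cite{Wo,Mc}. By Croke--Sharafutdinov \cite{CS}, it vanishes exactly on the tensors $cg+\mathcal L_Vg$, which are tangent to rescalings and isotopies. The {\it pressure distance} $\dP(g,g')\in[0,\infty]$ is the infimum of the lengths of piecewise smooth paths in $\calN$ from $g$ to $g'$.

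The basic question about $\dP$ is whether it separates points. On a finite-dimensional space, such as a Hitchin component \cite{BCLS}, this follows from the positivity of the form. Bridgeman \cite{Br} proved it for quasi-Fuchsian space, where the form has null directions. In infinite dimensions positivity is not enough. Michor--Mumford \cite{MM} showed that natural weak metrics on spaces of submanifolds and of diffeomorphisms have identically vanishing distance, while Clarke \cite{Cl} showed that the $L^2$ distance on the space of Riemannian metrics does separate points.

Pressure metrics in infinite dimensions were studied by Giulietti--Kloeckner--Lopes--Marcon \cite{GKLM} on spaces of potentials, and by Guillarmou--Knieper--Lefeuvre \cite{GKL} on spaces of metrics. The latter work is the closest to ours. It uses the Liouville measure in place of $m_g$, and bounds the resulting form from below by an $H^{-1/2}$ norm on divergence-free tensors, uniformly on small $C^\infty$ neighborhoods. An estimate of this kind does not bound the distance, since a short path may leave every such neighborhood. To our knowledge, whether $\dP$ separates points has remained open in every dimension.

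The purpose of this article is to answer this question for surfaces, and to reduce it in all dimensions to marked length spectrum rigidity. Normalize metrics to have entropy one, let $\ell_g(\gamma)$ be the length of the closed geodesic representing $\gamma\in\pi_1(M)$, and put
$$
D(g,g'):=\sup_{\gamma\neq1}\Big|\log\frac{\ell_g(\gamma)}{\ell_{g'}(\gamma)}\Big|.
$$
Our main result (Theorem \ref{MainThm}) is that each metric is the center of a $\dP$-ball on which the diameter of $M$ is bounded and
$$
\dP(g,g')\geq\exp\big(-C/D(g,g')\big).
$$
Thus metrics at pressure distance zero have the same marked length spectrum. By the theorem of Otal \cite{O1} and Croke \cite{Cr}, the pressure distance then makes the negatively curved metrics on a surface, up to isotopy and scaling, into a metric space (Corollary \ref{SurfaceCor}). In higher dimensions it separates isometry classes wherever the Burns--Katok conjecture \cite{BK} holds (Corollary \ref{HigherCor}). We do not treat the Liouville variant of \cite{GKL}.

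The proof uses the Bowen--Margulis measures of cylinders, in a fixed symbolic coding, as Lipschitz functions on $\calN$. The squared norms of their differentials are bounded by variances. The usual bounds for a variance come from a spectral gap on H\"older functions, and they degenerate when the curvature approaches zero. We replace H\"older continuity by an estimate of order $1/n$ that uses only the sign of the curvature and the constant of Gromov hyperbolicity (Lemmas \ref{FourPointLem} and \ref{WaltersLem}). This is enough to bound the variances in terms of quasi-isometry constants alone (Proposition \ref{VarianceProp}). We then show that these constants improve by themselves when the marked length spectrum is close to a given one (Proposition \ref{ImproveProp}), so that they cannot grow along a short path.

Several ingredients are borrowed. The device of using a Lipschitz function to confine short paths to a region with uniform estimates appears, with the volume as that function, in \cite{MM}, \cite{Cl} and \cite[\S5.2]{CR}. Lemma \ref{FourPointLem} is a quantitative form of the bolicity of nonpositively curved spaces \cite{KS}, and Lemma \ref{WaltersLem} is Walters' condition \cite{Wa} with a rate. The mixing estimate is a coupling argument in the spirit of \cite{BFG}, and the passage to the variance is Ibragimov's dyadic argument \cite{Ib}. Proposition \ref{ImproveProp} combines Otal's recovery of cross ratios from lengths \cite{O2} with an argument of Biswas \cite{Bi} on M\"obius maps.

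The article is organized as follows. Section \ref{PrelimSec} recalls the boundary at infinity and the symbolic description of \eqref{PressureDef}. Section \ref{UniformSec} contains the uniform estimates. In Section \ref{DistanceSec} we state and prove the main theorem, leaving one coarse-geometric lemma to an Appendix. Section \ref{RemarksSec} lists some questions that remain.

\section{Preliminaries}\label{PrelimSec}

The entropy depends smoothly on $g$ \cite{KKPW}, and replacing a path $g_t$ by $h(g_t)^2g_t$ does not change its length. We therefore work in
$$
\calN_1:=\{g\in\calN\,:\,h(g)=1\}.
$$
Let $X$ be the universal cover of $M$, with deck group $\Gamma$, and let $d_g$ be the distance on $X$ induced by $g$. Throughout, we fix $g_0\in\calN_1$ and $o\in X$, and write $d_0=d_{g_0}$, $\ell_0=\ell_{g_0}$ and $|\gamma|=d_0(o,\gamma o)$. All constants may depend on these choices and on the coding chosen below.

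\subsection{The boundary at infinity}

We refer to \cite{BH} for hyperbolic and CAT(0) spaces. The Gromov product in a metric space is
$$
(p|z)_q:=\tfrac12\big(d(q,p)+d(q,z)-d(p,z)\big).
$$
A geodesic space is {\it $\delta$-hyperbolic} if, in every triangle $q,p,z$, the points of $[q,p]$ and $[q,z]$ at distance $t\le(p|z)_q$ from $q$ are within $\delta$ of each other.

The spaces $(X,d_g)$ are bi-Lipschitz to one another and so have the same boundary $\partial X$. Each $\gamma\ne1$ has an attracting and a repelling fixed point $\gamma^\pm\in\partial X$. The pairs $(\gamma^+,\gamma^-)$ are dense in the set $\partial^2X$ of pairs of distinct boundary points. Given $g\in\calN$ and a base point $q\in X$, the limits
$$
G(\xi,\eta):=\lim_{p\to\xi,\,z\to\eta}(p|z)_q,\qquad
c(\gamma,\xi):=\lim_{z\to\xi}\big(d_g(q,\gamma z)-d_g(q,z)\big)
$$
define continuous functions on $\partial^2X$ and $\Gamma\times\partial X$. The function $G$ is symmetric, and
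\begin{equation}\label{CocycleEq}
\begin{gathered}
c(\gamma\gamma',\xi)=c(\gamma,\gamma'\xi)+c(\gamma',\xi),\qquad
c(\gamma,\gamma^\pm)=\pm\ell_g(\gamma),\\
2G(\gamma\xi,\gamma\eta)=2G(\xi,\eta)+c(\gamma,\xi)+c(\gamma,\eta).
\end{gathered}
\end{equation}
Directly from the definitions,
\begin{equation}\label{BusemannEq}
c(\gamma,\xi)=d_g(q,\gamma q)-2\lim_{z\to\xi}(\gamma^{-1}q|z)_q.
\end{equation}
Finally, since geodesic segments and rays extend to lines,
\begin{equation}\label{AntipodalEq}
\min_{\eta\ne\xi}G(\xi,\eta)=0\quad\text{for every }\xi,
\qquad \max_\xi c(\gamma,\xi)=d_g(q,\gamma q).
\end{equation}

\subsection{The coding}

By Bowen \cite{Bo}, the geodesic flow of $g_0$ is a finite-to-one H\"older factor of a suspension flow, with positive H\"older roof, over an irreducible two-sided subshift of finite type $(\Sigma,\sigma)$. The symbols label local sections of the flow, whose diameters and return times can be taken arbitrarily small. Choose a lift of each section to the unit tangent bundle of $X$. An orbit segment coded by two consecutive symbols $a,b$ then joins the lift of $a$ to a translate of the lift of $b$, by an element $\gamma_{ab}\in\Gamma$ that depends only on $a$ and $b$.

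After replacing $\sigma$ by a power on one cyclic class, and symbols by blocks, we may assume that $\Sigma$ is mixing. Fix $N$ such that, for any symbols $a,b$, there is an admissible word of length $N$ that begins with $a$ and can be followed by $b$.

For $x\in\Sigma$ put $\gamma_0(x)=1$ and $\gamma_i(x)=\gamma_{x_0x_1}\cdots\gamma_{x_{i-1}x_i}$. The points $\gamma_i(x)o$ follow the coded geodesic at bounded distance, so for some $Q\geq1$,
\begin{equation}\label{QuasiGeodEq}
Q^{-1}|i-j|-Q\le d_0\big(\gamma_i(x)o,\gamma_j(x)o\big)\le Q|i-j|.
\end{equation}
Let $\xi(x)\in\partial X$ be their limit. If $\sigma^mx=x$, then $\xi(x)=\gamma_m(x)^+$. Since the coding is onto and finite-to-one, every $\gamma\neq1$ has a positive power conjugate to such an element $\gamma_m(x)$.

Write $S_mf=\sum_{i=0}^{m-1}f\circ\sigma^i$. Given $g\in\calN_1$ and $q\in X$, define
\begin{equation}\label{RoofEq}
r(x):=c\big(\gamma_1(x),\xi(\sigma x)\big),\quad\text{so that}\quad
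S_mr(x)=c\big(\gamma_m(x),\xi(\sigma^mx)\big).
\end{equation}
This function depends only on $x_0,x_1,\dots$, and we also regard it as a function on the one-sided shift $\Sigma^+$. It is H\"older because $g$ is negatively curved, and
\begin{equation}\label{PeriodEq}
S_mr(x)=\ell_g(\gamma_m(x))\qquad\text{if }\sigma^mx=x.
\end{equation}
By Liv\v sic's theorem, the equilibrium state $\mu_g$ of $-r$ does not depend on $q$. For a H\"older function $f$ and an equilibrium state $\mu$ of a H\"older potential, let
$$
\Var(f,\mu):=\lim_{m\to\infty}\frac1m\Big\|S_mf-m\int f\,d\mu\Big\|^2_{L^2(\mu)}.
$$
The next lemma collects what we need from the thermodynamic formalism. We denote by $h_\Sigma$ the topological entropy of $\sigma$.

\begin{lem}\label{ResponseLem}
For $g\in\calN_1$, the function $-r$ has pressure zero. If $g_t$ is a smooth path in $\calN_1$ and $f$ is H\"older on $\Sigma$, then $\int f\,d\mu_{g_t}$ is $C^1$ in $t$, and
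$$
\Big|\frac d{dt}\int f\,d\mu_{g_t}\Big|\le\big(h_\Sigma\Var(f,\mu_{g_t})\big)^{1/2}\,\|\dot g_t\|_{g_t}.
$$
\end{lem}

\begin{proof}
The geodesic flow of $g$ is H\"older conjugate to a H\"older time change of that of $g_0$, compatibly with free homotopy classes (see \cite[Appendix B]{GKL}). It is therefore a finite-to-one H\"older factor of a suspension over $\Sigma$. By \eqref{PeriodEq} and Liv\v sic's theorem, the roof is cohomologous to $r$. As the entropy is one, $-r$ has pressure zero and $m_g$ is the image of the suspension of $\mu_g$ \cite[Chapter 6]{PP}. In particular $\int r\,d\mu_g$ is the entropy of $\mu_g$, which is at most $h_\Sigma$.

By structural stability with parameters \cite{LMM,KKPW}, near any $t_0$ there is a $C^1$ path $a_t$, in a H\"older space on the unit tangent bundle of $g_{t_0}$, whose integrals over closed orbits are the lengths $\ell_{g_t}$. Integrating $a_t$ over the fibers of the suspension gives a $C^1$ path $r_t$ in a H\"older space on $\Sigma$, with $r_t$ cohomologous to the function \eqref{RoofEq} of $g_t$. Differentiating the pressure gives $\int\dot r_t\,d\mu_{g_t}=0$.

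By the first variation of length, the periods of $\dot r_t$ are the integrals of $\frac12\dot g_t(v,v)$ over the closed geodesics of $g_t$. Liv\v sic's theorem and the formula for the variance of a suspension flow \cite{Ra} give
$$
\|\dot g_t\|^2_{g_t}=\frac{\Var(\dot r_t,\mu_{g_t})}{\int r_t\,d\mu_{g_t}}\geq\frac{\Var(\dot r_t,\mu_{g_t})}{h_\Sigma}.
$$
The pressure is analytic on H\"older spaces, its differential is the equilibrium state, and its Hessian is the covariance form that polarizes $\Var$ \cite[Chapter 4]{PP}, \cite{GKLM}. Hence $\frac d{dt}\int f\,d\mu_{g_t}$ is minus the covariance of $f$ and $\dot r_t$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Uniform estimates for the Bowen--Margulis measure}\label{UniformSec}

In this section we bound the variance in Lemma \ref{ResponseLem} uniformly on the following sets, whose definition involves no quantitative curvature bound.

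\begin{definition}\label{KDef}
For $L\geq1$, let $\calK_L$ be the set of $g\in\calN_1$ such that $\diam(M,g)\le L$ and, for some $q\in X$,
\begin{equation}\label{KEq}
L^{-1}|\gamma|-L\le d_g(q,\gamma q)\le L|\gamma|+L\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
\end{definition}

For $g\in\calK_L$ we always use such a point $q$ as base point. The map $\gamma o\mapsto\gamma q$ gives a quasi-isometry from $(X,d_0)$ to $(X,d_g)$ whose constants depend only on $L$. Thus $(X,d_g)$ is $\delta$-hyperbolic with $\delta=\delta(L)$, and the Morse lemma holds with uniform constants \cite[III.H.1]{BH}.

\subsection{A four-point inequality}

Hyperbolicity determines Gromov products up to a bounded error. Nonpositive curvature makes the error decay.

\begin{lem}\label{FourPointLem}
Let $q,p,z,z'$ be points of a $\delta$-hyperbolic {\rm CAT(0)} space, and let $B>0$. If $(p|z)_q\le B$ and $(p|z')_q\le B$, then
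$$
\big|(p|z)_q-(p|z')_q\big|\cdot(z|z')_q\le(B+3\delta)^2.
$$
\end{lem}

\begin{proof}
A Euclidean quadrilateral with consecutive sides $s,b,s',b'$ and diagonals $e,e'$ satisfies $e^2+e'^2\le s^2+s'^2+b^2+b'^2$ and Ptolemy's inequality $ee'\le ss'+bb'$. Hence
\begin{equation}\label{QuadEq}
(e+e')^2\le(s+s')^2+(b+b')^2.
\end{equation}
The same holds in a CAT(0) space, since there is then a planar quadrilateral with the same sides and with diagonals at least as long \cite[II.1.11]{BH}.

Put $T=(z|z')_q$. The claim is trivial if $T\le B$, so assume $T>B$. As $(p|z)_q\le B<T\le d(q,z)$, the points of $[q,z]$ at distances $B$ and $T$ from $q$ are within $\delta$ of points $p_1$ and $p_2$ of $[p,z]$. These occur in this order, and $d(p_1,p_2)=T-B$. Let $p_3$ be the point of $[q,z']$ at distance $T$ from $q$. Then $d(q,p_1)\le B+\delta$ and $d(p_2,p_3)\le2\delta$. By the triangle inequality, and by \eqref{QuadEq} for the quadrilateral $p_1,p_2,p_3,q$,
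$$
\begin{aligned}
2(p|z)_q-2(p|z')_q&=d(p,z')+d(q,z)-d(p,z)-d(q,z')\\
&\le d(p_1,p_3)+d(q,p_2)-d(p_1,p_2)-d(q,p_3)\\
&\le\frac{(B+3\delta)^2}{2(2T-B)}\le\frac{(B+3\delta)^2}{2T}.
\end{aligned}
$$
Exchanging $z$ and $z'$ gives the opposite bound.
\end{proof}

For a word $u$ and $y\in\Sigma^+$, we write $uy$ for their concatenation.

\begin{lem}\label{WaltersLem}
There is $A=A(L)$ such that, for every $g\in\calK_L$, we have $|r|\le A$ and
\begin{equation}\label{WaltersEq}
|S_mr(uy)-S_mr(uy')|\le A/n
\end{equation}
whenever $y,y'\in\Sigma^+$ agree in their first $n\geq1$ symbols and $u$ is a word of any length $m$ with $uy$ admissible.
\end{lem}

\begin{proof}
The first bound holds because $|r(x)|\le d_g(q,\gamma_{x_0x_1}q)$. For the second, let $\gamma=\gamma_m(uy)=\gamma_m(uy')$, and for $i\geq n$ put
$$
p=\gamma^{-1}q,\qquad z=\gamma_i(y)q,\qquad z'=\gamma_i(y')q.
$$
By \eqref{BusemannEq} and \eqref{RoofEq}, the left side of \eqref{WaltersEq} is the limit of $2|(p|z)_q-(p|z')_q|$ as $i\to\infty$.

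By \eqref{QuasiGeodEq} and \eqref{KEq}, the points $\gamma^{-1}\gamma_j(uy)q$ form a quasi-geodesic with constants depending only on $L$. It runs from $p$ through $q$, then through $q':=\gamma_{n-1}(y)q=\gamma_{n-1}(y')q$, and on to $z$. The Morse lemma gives $B=B(L)$ such that $q$ is within $B$ of $[p,z]$ and $q'$ is within $B$ of $[q,z]$. The same holds for $z'$. Therefore $(p|z)_q$ and $(p|z')_q$ lie in $[0,B]$, and
$$
(z|z')_q\geq d_g(q,q')-2B\geq n/C-C
$$
with $C=C(L)$. For $n\geq2C^2$ we apply Lemma \ref{FourPointLem}, and for smaller $n$ the bound $2B$ suffices.
\end{proof}

\subsection{Mixing}

Let $g\in\calK_L$. In the rest of this section, constants depend only on $L$. Since $-r$ is H\"older and has pressure zero, the Ruelle--Perron--Frobenius theorem \cite[Chapter 2]{PP} shows that
$$
w(y):=\lim_{m\to\infty}\sum_ue^{-S_mr(uy)}
$$
exists and is positive. Here the sum is over words $u$ of length $m$ with $uy$ admissible. Moreover, the conditional law under $\mu_g$ of the past $(x_i)_{i<0}$, given $(x_i)_{i\geq0}=y$, is the probability measure $P_y$ determined by
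\begin{equation}\label{KernelEq}
P_y(u):=P_y(x_{-m}\cdots x_{-1}=u)=e^{-S_mr(uy)}\,\frac{w(uy)}{w(y)}.
\end{equation}
Conditioned on this event, the rest of the past has law $P_{uy}$.

Suppose that $y$ and $y'$ agree in their first $n\geq1$ symbols. Then \eqref{WaltersEq} gives $|\log w(y)-\log w(y')|\le A/n$, and hence
\begin{equation}\label{RatioEq}
e^{-3A/n}P_{y'}\le P_y\le e^{3A/n}P_{y'}.
\end{equation}
For arbitrary $y,y'$, choose $u$ of length $N$ beginning with $y'_0$ and with $uy$ admissible. Since $P_y(u)\le1$, we get $w(y)\geq e^{-NA}w(uy)\geq e^{-(N+1)A}w(y')$. So, with $\theta:=e^{-(N+2)A}$,
\begin{equation}\label{LowerEq}
P_y(u)\geq\theta^m,\qquad \mu_g[u]\geq\theta^{m+N}
\end{equation}
for admissible words $u$ of length $m$. In the first inequality $uy$ is assumed admissible. In the second, $[u]$ is the cylinder defined by $u$, and the bound follows from the first because $u$ can be joined to any $y$ by at most $N$ symbols.

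For $k\geq1$, define
$$
\varphi(k):=\sup|P_y(E)-P_{y'}(E)|,
$$
the supremum being over $y,y'\in\Sigma^+$ and events $E$ depending only on $(x_i)_{i\le-k}$.

\begin{lem}\label{MixingLem}
There are $C,\alpha>0$ such that $\varphi(k)\le Ck^{-\alpha}$ for all $g\in\calK_L$ and $k\geq1$.
\end{lem}

\begin{proof}
Fix $y^*\in\Sigma^+$. Given $y$, choose $u$ of length $N$ beginning with $y^*_0$ and with $uy$ admissible. By \eqref{RatioEq} and \eqref{LowerEq}, the law of $(x_{i-N})_{i<0}$ under $P_y$ is at least
$$
P_y(u)P_{uy}\geq\kappa P_{y^*},\qquad\kappa:=\theta^Ne^{-3A}.
$$
Thus $\varphi(k)\le1-\kappa$ for $k>N$.

Next, fix $y,y'$ and $k$. The laws of $x_{-2k}\cdots x_{-k-1}$ under $P_y$ and $P_{y'}$ differ by at most $\varphi(k)$ on any event. We can therefore couple the two laws of the word $x_{-2k}\cdots x_{-1}$ so that the resulting random words $u,u'$ agree in their first $k$ symbols with probability at least $1-\varphi(k)$.

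Let $E$ depend only on $(x_i)_{i\le-3k}$, and let $E'$ be its shift by $2k$, which depends only on $(x_i)_{i\le-k}$. Then $P_y(E)-P_{y'}(E)$ is the expectation of $P_{uy}(E')-P_{u'y'}(E')$. This difference is always at most $\varphi(k)$ in absolute value. When the first $k$ symbols agree, it is at most $3A/k$ by \eqref{RatioEq}. Consequently, for $k>N$,
$$
\varphi(3k)\le\varphi(k)^2+3A/k\le(1-\kappa)\varphi(k)+3A/k.
$$
So $\varphi(3^i(N+1))$ decays exponentially in $i$, with uniform constants. As $\varphi$ is nonincreasing, the lemma follows.
\end{proof}

\subsection{The variance}

The rate in Lemma \ref{MixingLem} need not be summable. It is summable over dyadic scales, and that is all the variance requires.

\begin{prop}\label{VarianceProp}
There is $C=C(L)$ such that $\Var(\mathbf 1_{[u]},\mu_g)\le Cn^2$ for every $g\in\calK_L$ and every admissible word $u$ of length $n$.
\end{prop}

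\begin{proof}
Let $f=\mathbf 1_{[u]}-\mu_g[u]$ and $s(k)=\|S_kf\|_{L^2(\mu_g)}$. We use Ibragimov's covariance inequality \cite[Theorem 17.2.3]{IL}: if $U$ depends on $(x_i)_{i\le-k}$ and $V$ on $(x_i)_{i\geq0}$, then their covariance is at most $2\varphi(k)^{1/2}\|U\|_2\|V\|_2$ in absolute value.

Put $k'=\lceil k^{1/3}\rceil$ and $j=n+k'$. Then
$$
S_{2k}f=S_kf+(S_kf)\circ\sigma^{k+j}+(S_jf)\circ\sigma^k-(S_jf)\circ\sigma^{2k}.
$$
The first two terms depend on sets of coordinates at least $k'$ apart, and each of the last two is bounded by $j$. Hence
$$
s(2k)\le\sqrt2\,\big(1+2\varphi(k')^{1/2}\big)^{1/2}s(k)+2(n+k').
$$
By Lemma \ref{MixingLem}, the numbers $b_i=2^{-i/2}s(2^i)$ satisfy
$$
b_{i+1}\le\big(1+C2^{-\alpha i/6}\big)b_i+Cn\,2^{-i/6},\qquad b_0\le1.
$$
It follows that $b_i\le C'n$ for all $i$. The variance is the limit of $b_i^2$.
\end{proof}

\section{The distance function}\label{DistanceSec}

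\subsection{The main theorem}

We now state our result, whose proof takes up the rest of the section.

\begin{theo}\label{MainThm}
For every $g_0\in\calN_1$ there are $\varepsilon,C>0$ with the following property. If $g,g'\in\calN_1$ are at pressure distance less than $\varepsilon$ from $g_0$, then $\diam(M,g)\le C$ and
\begin{equation}\label{MainEq}
\dP(g,g')\geq\exp\big(-C/D(g,g')\big),
\end{equation}
the right side being zero if $D(g,g')=0$. In particular, two metrics in $\calN_1$ at pressure distance zero have the same marked length spectrum.
\end{theo}

In negative curvature the injectivity radius is half the length of a shortest closed geodesic. So the theorem also shows that it is a $\dP$-continuous function on $\calN_1$.

\begin{cor}\label{SurfaceCor}
Let $M$ be a closed orientable surface of genus at least two. Then $\dP$ is a finite distance function on $\calN/(\Diff_0(M)\times\RR_{>0})$.
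\end{cor}

\begin{proof}
If $\bar g$ is hyperbolic and $e^{2f}\bar g$ is negatively curved, then so is $e^{2tf}\bar g$ for $0\le t\le1$, since its curvature has the sign of $-1-t\Delta_{\bar g}f$. The hyperbolic metrics form a connected set, so $\calN$ is connected and $\dP$ is finite. Rescalings and isotopies give paths of length zero, so $\dP$ descends to the quotient. If $g,g'\in\calN_1$ and $\dP(g,g')=0$, then $\ell_g=\ell_{g'}$ by Theorem \ref{MainThm}. By \cite{O1,Cr}, the two metrics differ by a diffeomorphism isotopic to the identity.
\end{proof}

The Burns--Katok conjecture asserts that negatively curved metrics with the same marked length spectrum are isometric in every dimension. It would thus imply that $\dP$ always separates isometry classes. Its known cases give the following.

\begin{cor}\label{HigherCor}
Let $M$ have any dimension, and let $g,g'\in\calN_1$ satisfy $\dP(g,g')=0$. Then $g$ and $g'$ are isometric if they are conformal \cite{Ka}, if $g$ is locally symmetric \cite{BCG,Ha}, or if $g'$ lies in a sufficiently small $C^\infty$ neighborhood of $g$ \cite{GL}.
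\end{cor}

\subsection{Paths with bounded coarse geometry}

We first treat paths that are already known to stay in some $\calK_L$.

\begin{prop}\label{PathProp}
For each $L$ there is $C_L$ such that, if $g$ and $g'$ are joined by a piecewise smooth path in $\calK_L$ of length at most $l\in(0,1)$, then
$$
D(g,g')\le\frac{C_L}{\log(1/l)}.
$$
\end{prop}

\begin{proof}
Let $u$ be an admissible word of length $n$. Lemma \ref{ResponseLem} and Proposition \ref{VarianceProp} give $|\mu_g[u]-\mu_{g'}[u]|\le Cnl$. By \eqref{LowerEq},
\begin{equation}\label{LogCylEq}
\big|\log\mu_g[u]-\log\mu_{g'}[u]\big|\le Cn\theta^{-n-N}l.
\end{equation}
For $x\in\Sigma^+$ put $\rho_g(x)=-\log P_{\sigma x}(x_0)$. The ratio $\mu_g[x_0\cdots x_n]/\mu_g[x_1\cdots x_n]$ is an average of $P_y(x_0)$ over $y\in[x_1\cdots x_n]$. So by \eqref{RatioEq},
$$
\Big|\rho_g(x)+\log\frac{\mu_g[x_0\cdots x_n]}{\mu_g[x_1\cdots x_n]}\Big|\le\frac{3A}n,
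$$
and likewise for $g'$. Together with \eqref{LogCylEq}, this gives $C_1=C_1(L)\geq2$ such that
$$
\sup|\rho_g-\rho_{g'}|\le6A/n+C_1^n\,l\qquad\text{for all }n\geq1.
$$
Take $n=\lceil\log(1/l)/(2\log C_1)\rceil$. Then $C_1^nl\le C_1\sqrt l$, and the right side is at most $C_2/\log(1/l)$.

By \eqref{KernelEq}, $\rho_g$ is cohomologous to $r$. If $\sigma^mx=x$ and $\gamma=\gamma_m(x)$, then \eqref{PeriodEq} yields
$$
|\ell_g(\gamma)-\ell_{g'}(\gamma)|\le\frac{C_2\,m}{\log(1/l)}.
$$
Applying \eqref{QuasiGeodEq} and \eqref{KEq} to the powers of $\gamma$ shows that both lengths are at least $m/(QL)$. This gives the required bound on the logarithm of their ratio. Every nontrivial element of $\Gamma$ has a power conjugate to such a $\gamma$, so the proposition follows.
\end{proof}

\subsection{Improving the coarse constants}

It remains to rule out a path along which the marked length spectrum barely moves while the constant $L$ tends to infinity. The point of the next proposition is that $L_0$ does not depend on $L$.

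\begin{prop}\label{ImproveProp}
There is $L_0$ with the following property. For every $L$ there is $\tau>0$ such that every $g\in\calK_L$ with $D(g_0,g)\le\tau$ lies in $\calK_{L_0}$.
\end{prop}

The following lemma, proved in the Appendix, reduces this to bounding finitely many displacements.

\begin{lem}\label{CoarseLem}
There is a finite set $F\subset\Gamma$, and for every $R>0$ a constant $L(R)$, such that the following holds. If $g\in\calN_1$ satisfies $\ell_g\geq\ell_0/2$, and some $q\in X$ satisfies $d_g(q,\gamma q)\le R$ for all $\gamma\in F$, then $g\in\calK_{L(R)}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{ImproveProp}]
Choose $\delta_0$ such that
$$
(p|z)_o\geq\min\{(p|z')_o,(z'|z)_o\}-\delta_0
$$
for all $p,z,z'$ in $(X,d_0)$. Put
$$
R:=\max_{\gamma\in F}|\gamma|+2\diam(M,g_0)+4\delta_0+1,\qquad L_0:=L(R).
$$
Let $g_1,g_2,\dots\in\calK_L$, with base points $q_k$, satisfy $D(g_0,g_k)\to0$. It suffices to show that some $g_k$ with $k\geq1$ lies in $\calK_{L_0}$. Let $G_k,c_k$ be the boundary functions of $(g_k,q_k)$, and $G_0,c_0$ those of $(g_0,o)$.

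\smallskip
{\it Step 1: a limit.} The Gromov product of two boundary points is, up to a constant depending on $\delta$, the distance from the base point to the line joining them. So the Morse lemma gives $C=C(L)$ with
\begin{equation}\label{CompareEq}
G_0/C-C\le G_k\le CG_0+C.
\end{equation}
Thus the $G_k$ are uniformly bounded on compact subsets of $\partial^2X$, and $G_k(\eta,\eta')\to\infty$ uniformly in $k$ as $\eta'\to\eta$. Letting $p,z,z'$ tend to the boundary in Lemma \ref{FourPointLem}, and using the symmetry of $G_k$, we see that the $G_k$ are locally equicontinuous. By \eqref{BusemannEq} and the same lemma with $p=\gamma^{-1}q_k$, the functions $c_k(\gamma,\cdot)$ are uniformly bounded and equicontinuous for each $\gamma$.

Pass to a subsequence along which $G_k\to G_\infty$ locally uniformly and $c_k(\gamma,\cdot)\to c_\infty(\gamma,\cdot)$ uniformly for each $\gamma$. The limits satisfy \eqref{CocycleEq} with $\ell_0$ in place of $\ell_g$. By \eqref{CompareEq}, points $\eta_k$ with $G_k(\xi,\eta_k)=0$ stay away from $\xi$. Hence \eqref{AntipodalEq} gives
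\begin{equation}\label{LimitEq}
\min_{\eta\neq\xi}G_\infty(\xi,\eta)=0\quad\text{for every }\xi,\qquad
\max_\xi c_\infty(\gamma,\xi)=\lim_{k\to\infty}d_{g_k}(q_k,\gamma q_k).
\end{equation}

\smallskip
{\it Step 2: the cross ratios agree.} Put $G=G_\infty-G_0$ and $c=c_\infty-c_0$. These satisfy \eqref{CocycleEq} with $c(\gamma,\gamma^\pm)=0$. Taking $\eta=\gamma^-$ there gives
$$
c(\gamma,\xi)=2G(\gamma\xi,\gamma^-)-2G(\xi,\gamma^-)\qquad\text{for }\xi\neq\gamma^-.
$$
Let $\alpha,\beta\in\Gamma$ have four distinct fixed points. Put $\xi_j=(\alpha^j\beta^j)^+$ and $\eta_j=\beta^j\xi_j=(\beta^j\alpha^j)^+$. Then $\alpha^j\eta_j=\xi_j$, while $\xi_j\to\alpha^+$ and $\eta_j\to\beta^+$. For large $j$,
$$
\begin{aligned}
0=c(\alpha^j\beta^j,\xi_j)&=c(\alpha^j,\eta_j)+c(\beta^j,\xi_j)\\
&=2\big(G(\xi_j,\alpha^-)-G(\eta_j,\alpha^-)+G(\eta_j,\beta^-)-G(\xi_j,\beta^-)\big).
\end{aligned}
$$
Let $j\to\infty$. By the density of pairs of fixed points,
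$$
G(\xi,\eta)+G(\xi',\eta')=G(\xi,\eta')+G(\xi',\eta)
$$
for any four distinct boundary points. It follows that
$$
\psi(\xi):=\tfrac12\big(G(\xi,\eta)+G(\xi,\eta')-G(\eta,\eta')\big)
$$
does not depend on the distinct points $\eta,\eta'\ne\xi$. The function $\psi$ is continuous, and
\begin{equation}\label{SplitEq}
G(\xi,\eta)=\psi(\xi)+\psi(\eta),\qquad c(\gamma,\xi)=2\psi(\gamma\xi)-2\psi(\xi).
\end{equation}
To obtain the second identity, note that by \eqref{CocycleEq} the difference of its two sides takes opposite values at any two distinct points, and so vanishes.

\smallskip
{\it Step 3: moving the base point.} In this step Gromov products are taken in $(X,d_0)$. If $o$ is replaced by $p\in X$ in the definition of $G_0$ and $c_0$, then \eqref{SplitEq} remains true with $\psi$ replaced by
$$
\psi_p(\xi):=\psi(\xi)-\tfrac12d_0(o,p)+(p|\xi)_o.
$$
Let $\xi$ maximize $\psi_p$, and use \eqref{LimitEq} to choose $\eta$ with $G_\infty(\xi,\eta)=0$. Then $\psi_p(\xi)+\psi_p(\eta)=-(\xi|\eta)_p\le0$. So for every $p$,
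\begin{equation}\label{MaxMinEq}
\max\psi_p\le-\min\psi_p.
\end{equation}
In particular, $\min\psi=-s$ for some $s\geq0$. Let $\zeta$ attain this minimum. Since $G_\infty\geq0$, we have $\psi(\xi)\geq s-G_0(\xi,\zeta)$ for $\xi\ne\zeta$. As also $\psi\geq-s$,
$$
\psi(\xi)\geq s-\min\{2s,G_0(\xi,\zeta)\}.
$$
Let $p$ be the point at distance $2s$ from $o$ on the ray toward $\zeta$. Then $(p|\zeta)_o=2s$, so
$$
(p|\xi)_o\geq\min\{2s,G_0(\xi,\zeta)\}-\delta_0.
$$
Adding these inequalities gives $\psi_p\geq-\delta_0$ away from $\zeta$, and hence everywhere. By \eqref{MaxMinEq}, $|\psi_p|\le\delta_0$. Now \eqref{SplitEq}, \eqref{LimitEq} and \eqref{AntipodalEq} give
$$
\lim_{k\to\infty}d_{g_k}(q_k,\gamma q_k)\le d_0(p,\gamma p)+4\delta_0\qquad\text{for all }\gamma\in\Gamma.
$$

Choose $\gamma_*\in\Gamma$ with $d_0(\gamma_*p,o)\le\diam(M,g_0)$, and put $q_k'=\gamma_*q_k$. Applying the last inequality to $\gamma_*^{-1}\gamma\gamma_*$, we find that $d_{g_k}(q_k',\gamma q_k')\le R$ for all $\gamma\in F$ and all large $k$. Also $\ell_{g_k}\geq\ell_0/2$ for large $k$. By Lemma \ref{CoarseLem}, these $g_k$ lie in $\calK_{L_0}$.
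\end{proof}

\subsection{Short paths}

We can now combine the two propositions.

\begin{proof}[Proof of Theorem \ref{MainThm}]
The metric $g_0$ lies in some $\calK_L$, and so in $\calK_{L_0}$ by Proposition \ref{ImproveProp}. Let $\tau$ be given by that proposition for $L=2L_0$. Choose $l_0\in(0,1)$ such that $C_{2L_0}/\log(1/l_0)\le\tau$, with $C_{2L_0}$ as in Proposition \ref{PathProp}.

We claim that every piecewise smooth path $\{g_t\}_{t\in[0,1]}$ in $\calN_1$ that starts at $g_0$ and has length at most $l_0$ lies in $\calK_{L_0}$. Choose $0=t_0<\dots<t_m=1$ such that $d_{g_t}$ and $d_{g_{t_i}}$ differ by a factor of at most $2$ for $t\in[t_i,t_{i+1}]$. Suppose that $g_t\in\calK_{L_0}$ for $t\le t_i$. Then $g_t\in\calK_{2L_0}$ for $t\le t_{i+1}$. For these $t$, Proposition \ref{PathProp} gives $D(g_0,g_t)\le\tau$, and Proposition \ref{ImproveProp} then gives $g_t\in\calK_{L_0}$. The claim follows by induction on $i$.

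Put $\varepsilon=l_0/3$, and let $g,g'$ be at distance less than $\varepsilon$ from $g_0$. By the claim, $\diam(M,g)\le L_0$. Let $\dP(g,g')<l<2\varepsilon$, and take a path from $g$ to $g'$ of length at most $l$. Precede it by a path from $g_0$ to $g$ of length less than $\varepsilon$. By the claim, the whole path lies in $\calK_{L_0}$. Proposition \ref{PathProp} gives $D(g,g')\le C_{L_0}/\log(1/l)$. Letting $l$ decrease to $\dP(g,g')$ proves \eqref{MainEq}, with $C=\max\{L_0,C_{L_0}\}$. The last assertion of the theorem follows on taking $g_0$ to be one of the two metrics.
\end{proof}

\section{Remarks and open questions}\label{RemarksSec}

\subsection{The Liouville measure}

The metric of \cite{GKL} uses the variance with respect to the Liouville measure. At locally symmetric metrics this measure equals $m_g$, so the two metrics restrict to multiples of the same metric on Teichm\"uller space. In general, however, the Liouville measure is the equilibrium state of minus the logarithmic unstable Jacobian. That potential is governed by the curvature, and we know of no analogue of Lemma \ref{WaltersLem} for it. Our argument does not decide whether the corresponding distance separates points.

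\subsection{The topology and the completion}

Theorem \ref{MainThm} shows that convergence for $\dP$ implies convergence for $D$. We do not know whether the converse holds for surfaces, or whether the logarithmic modulus can be replaced by a H\"older one. Since \eqref{MainEq} holds for all pairs in a ball, the marked length spectrum extends continuously to the metric completion of that ball. It would be interesting to know which singular nonpositively curved metrics occur as points of this completion.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{CoarseLem}]
We take $F$ to be the union of three finite sets, one for each inequality in Definition \ref{KDef}.

First, let $F$ contain a generating set of $\Gamma$. Then $d_g(q,\gamma q)$ is at most $R$ times the word length of $\gamma$. By the \v Svarc--Milnor lemma, this gives the upper bound in \eqref{KEq}.

Second, hyperbolic groups have the U-property of \cite{DGLM}. Since $|\cdot|$ and $\ell_0$ are comparable to word length and to minimal word length in a conjugacy class, this provides a finite set $F_1\subset\Gamma$ and a constant $C$ such that
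$$
|\gamma|\le C\max_{\beta\in F_1}\ell_0(\beta\gamma)+C\qquad\text{for all }\gamma\in\Gamma,
$$
where $\ell_0(1)=0$. Let $F$ contain $F_1$. For $\beta\in F_1$,
$$
d_g(q,\gamma q)\geq d_g(q,\beta\gamma q)-R\geq\ell_g(\beta\gamma)-R\geq\tfrac12\ell_0(\beta\gamma)-R.
$$
This gives the lower bound in \eqref{KEq}.

Third, fix a triangulation of $M$ with ordered vertices, and a lift $v_i\in X$ of each vertex. Let $F$ contain every $\gamma$ such that some $v_i$ and $\gamma v_j$ lie in a common simplex of the lifted triangulation. Define $\Psi(\gamma v_i)=\gamma q$, and extend $\Psi$ over the ordered simplices by coning along $g$-geodesics. This yields a continuous equivariant map $\Psi:X\to X$. Balls in $(X,d_g)$ are convex, so the image of $\Psi$ lies within distance $R$ of $\Gamma q$.

The geodesic homotopy from $\Psi$ to the identity is equivariant. Hence the map of $M$ induced by $\Psi$ has degree one modulo two, and is onto. Thus every point of $(M,g)$ is within $R$ of the projection of $q$, and $\diam(M,g)\le2R$.
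\end{proof}

\end{document}
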